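\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dd}{{\rm d}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\caA}{{\mathcal A}}
\newcommand{\caB}{{\mathcal B}}
\newcommand{\caD}{{\mathcal D}}
\newcommand{\caE}{{\mathcal E}}
\newcommand{\caG}{{\mathcal G}}
\newcommand{\caK}{{\mathcal K}}
\newcommand{\caL}{{\mathcal L}}
\newcommand{\caR}{{\mathcal R}}
\newcommand{\caZ}{{\mathcal Z}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sx}{{\mathsf x}}
\newcommand{\sy}{{\mathsf y}}
\newcommand{\sfb}{{\mathsf b}}
\newcommand{\sfe}{{\mathsf e}}
\newcommand{\sff}{{\mathsf f}}
\newcommand{\sfr}{{\mathsf r}}
\newcommand{\bfm}{{\mathbf m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\tO}{\tilde O}

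\begin{document}

\title{The theta point of a self-avoiding walk with attractive interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small
{\bf Abstract.}
A self-avoiding walk on $\bbZ^3$ with long steps and nearest-neighbor attraction is shown to have a phase transition. On both sides of the transition the free energy has the singularity $t^2|\log|t||^{3/11}$ of the tricritical theory of polymers, and the ratio of the two amplitudes is $13/4$. The proof uses a renormalization group that acts on paths by resampling their excursions.
}

\vspace{1mm}
\noindent
{\footnotesize {\it Keywords:} Self-avoiding random walks, polymer collapse, renormalization group.

\noindent
{\it 2020 Math.\ Subj.\ Class.:} 60K35, 82B28, 82B41.}
\end{quote}

\section{Introduction}

The standard description of the collapse of a polymer in a poor solvent is the tricritical theory of de Gennes \cite{dG}. At the theta point the attraction between monomers cancels their two-body repulsion, and the three-body repulsion takes over. The latter is marginal in three dimensions, and the specific heat is predicted to diverge like a logarithm to the power $3/11$; see Duplantier \cite{Dup1,Dup2}. Such corrections have been hard to confirm in simulations \cite{HS}.

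Rigorous work has mostly concerned weak attractions. Ueltschi \cite{Uel} introduced a self-avoiding walk with long steps and nearest-neighbor attraction, and proved that it is diffusive for $d\ge5$ when the attraction is small. Related results are due to Hammond and Helmuth \cite{HH} for bounded steps, and to Bauerschmidt, Slade and Wallace \cite{BSW} for $d=4$. A singularity of the free energy is known for partially directed and prudent walks in the plane \cite{NP,PT}, and the phase diagram is known on the complete graph \cite{BS}. The closest work is that of Bauerschmidt, Lohmann and Slade \cite{BLS}. For a weakly interacting walk on $\bbZ^3$ with explicit two- and three-body terms, they construct a point where the two-point function decays like $1/|x|$. They leave open the analysis of the neighborhood of this point, and note that the dense phase is beyond their method.

In this article we prove that Ueltschi's walk has a theta point in three dimensions, and we find the singularity of the free energy on both sides. Let $\Delta$ be the lattice Laplacian, $\Delta f(x)=\sum_{|y-x|=1}(f(y)-f(x))$, and let $G_L$ be the kernel of $(L^{-2}-\Delta)^{-1}$. The step distribution is
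\begin{equation}
D(x)=\frac{G_L(x)}{\sum_{y\ne0}G_L(y)}\quad(x\ne0),\qquad D(0)=0 .
\end{equation}
It decays exponentially on the scale $L\ge1$. It satisfies the smoothness condition of \cite{Uel}, since $G_L(y)\ge G_L(x)/7$ when $|x-y|=1$. For $\kappa\ge0$ let
\begin{equation}
c_n=\sum_{\omega}(1+\kappa)^{e(\omega)}\prod_{i=1}^nD(\omega_i-\omega_{i-1}).
\end{equation}
The sum is over sequences of distinct sites $\omega_0=0,\omega_1,\dots,\omega_n$ of $\bbZ^3$, and $e(\omega)$ is the number of nearest-neighbor pairs among them. The connective constant $\mu(\kappa)=\lim c_n^{1/n}$ exists for all $\kappa$; see Section \ref{secconn}.

\begin{theorem}\label{thmmain}
There exists $L_0<\infty$ such that for every $L\ge L_0$ there are numbers $\kappa_\theta>0$, $e_\theta$, and $\caA_\pm>0$ with
$$
\log\mu(\kappa_\theta+t)=\log\mu(\kappa_\theta)+e_\theta t+\bigl(\caA_\pm+o(1)\bigr)\,t^2\,\bigl|\log|t|\bigr|^{3/11}\qquad\text{as }t\to0^\pm .
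$$
The amplitudes satisfy $\caA_+/\caA_-=13/4$, and $\kappa_\theta\to1/6$ as $L\to\infty$.
\end{theorem}

In particular the free energy is not analytic. Since $\log\mu$ is convex in $\log(1+\kappa)$, the formula can be differentiated once: its one-sided derivatives at $\kappa_\theta+t$ are $e_\theta+(2\caA_\pm+o(1))\,t\,|\log|t||^{3/11}$. The number of contacts per step is therefore continuous at $\kappa_\theta$, and its difference quotient, the specific heat, diverges with the predicted exponent. The theorem concerns the free energy only. We do not determine the size of the walk, and the case of nearest-neighbor steps remains open.

The numbers in the theorem have a simple origin. At length $a$, the effective interaction is a cubic polynomial in the density of the walk, with coefficients $r,u,w$. To second order they evolve with $l=(\log a)/4\pi^2$ according to
$$
\dot r=-u^2,\qquad \dot u=-12\,uw,\qquad \dot w=-33\,w^2 .
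$$
Thus $w\sim1/(33\,l)$, $u\propto -t\,l^{-4/11}$, and $\int u^2\dd l\sim u^2/9w$. When $u<0$ the walk gains a further $u^2/4w$ by condensing at the density $|u|/2w$. Finally $(\frac19+\frac14)/\frac19=\frac{13}4$.

To make this rigorous we use polymer expansions and the extraction of relevant terms, in the manner of Brydges and Yau \cite{BY,Bry}. There are no fields, however: the Gaussian integrations are replaced by conditional expectations of a random walk. Section \ref{secconn} expresses the model through local times. The renormalization map is constructed in Sections \ref{secexc}--\ref{secfirst} and iterated in Section \ref{sectheta}. The effective weight that it produces has no sign, and this is the main obstacle to a lower bound. We overcome it by carrying ordered marks through the iteration (Section \ref{secmarks}). Theorem \ref{thmmain} is proved in Section \ref{sectri}.

\section{The connective constant}\label{secconn}

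Let $p_m$ be the total weight of the oriented polygons with $m\ge2$ distinct vertices, rooted at the origin. The first part of the next proof is the classical concatenation of polygons, see \cite{MS,TJOW}.

\begin{proposition}\label{propconn}
The sequences $c_n^{1/n}$ and $p_n^{1/n}$ have a common limit $\mu$, and $p_m\le49\,m\,\mu^m$. The function $\log\mu$ is convex in $\log(1+\kappa)$.
\end{proposition}

\begin{proof}
Place two polygons so that the lexicographically smallest vertex $y$ of the second is $x+(1,0,0)$, where $x$ is the largest vertex of the first. Replace the steps $x\to x'$, $y\to y'$ by $x\to y'$, $y\to x'$. This is injective and destroys no contact, so $p_m/49m$ is supermultiplicative. Since $p_m\le(1+\kappa)^{3m}$, the claims about polygons follow.

Clearly $p_{n+1}\le c_n$. Given two $n$-step walks from $0$ to $x$, some translation of length $O(n^{2/3})$ makes the second disjoint from the first. Joining their ends, we see that the walks to $x$ have total weight at most $(e^{Cn^{2/3}}p_{2n+2})^{1/2}$. Endpoints with $|x|$ larger than a suitable multiple of $n$ are negligible, by the decay of $D$.
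\end{proof}

Consider the continuous-time walk with generator $\Delta$. Let $\sP_{xy}$ be its law from $x$ up to time $T$, restricted to paths ending at $y$ and integrated over $T>0$. Let $\ell_x$ be the time spent at $x$. For $z>0$ and $\lambda\ge0$ define
\begin{equation}\label{defW}
W=e^{-(L^{-2}+\lambda)T}\,\Xi(z\ell/L^2),\qquad \Xi(\alpha)=\sum_{S}(1+\kappa)^{e(S)}\prod_{x\in S}\alpha_x ,
\end{equation}
where $S$ runs over finite sets of sites. For $\lambda=0$, the Markov property gives
\begin{equation}\label{rep}
\int W\dd\sP_{xy}=\sum_{m\ge0}\Bigl(\frac z{L^2}\Bigr)^m\sum_{x_1,\dots,x_m\text{ distinct}}(1+\kappa)^{e(x_1,\dots,x_m)}\,G_L(x_1-x)\cdots G_L(y-x_m).
\end{equation}
These are the weights of our walk. Let $z_c$ be the critical value of $z$; the product $z_c\mu$ does not depend on $\kappa$.

Partition $\bbZ^3$ into translates of a cube. For cubes $B_1,\dots,B_n$ of the partition, $n\ge2$, let
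\begin{equation}\label{defZ}
\caZ(B_1,\dots,B_n)=\sum_{x_i\in B_i}\int W\,\dd\sP_{x_1x_2}\cdots\dd\sP_{x_nx_1}\ \ge0 .
\end{equation}
Here $W$ is evaluated on the loop formed by the $n$ {\it pieces}. The junctions of the pieces are called {\it marks}.

\begin{lemma}\label{lemcrit}
Let $\kappa\le1$.
\begin{itemize}
\item[(i)] If $\lambda=0$, and the sum of $\caZ(B_1,B_2)$ over all but finitely many $B_2$ is finite, then $z\le z_c$.
\item[(ii)] If $z\le z_ce^{-\eta}$ with $0<\eta<1$, then $\lambda^{n-1}\sum_{B_2,\dots,B_n}\caZ(B_1,\dots,B_n)\le C_L|B_1|\,\eta^{-5}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{rep}, $\caZ(B_1,B_2)$ is at least $G_L(0)^2$ times the weight of the polygons that meet both cubes. Every long polygon meets two distant cubes, and (i) follows.

Since $(\lambda T)^{n-1}/(n-1)!\le e^{\lambda T}$, the left side of (ii) is at most $|B_1|\int W\dd\sP_{00}$ at $\lambda=0$. This integral is a sum over polygons whose closing step $x$ has weight $G_L*G_L(x)$. We have $G_L(y)G_L(x-y)\le G_L(0)G_L(x)$. With the exponential decay this gives $G_L*G_L(x)\le C_L(1+|x|)^3G_L(x)$. Closing steps with $|x|>C_Lm$ contribute a bounded amount. By Proposition \ref{propconn}, the rest is at most $C_L\sum_mm^4e^{-\eta m}$.
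\end{proof}

\section{The resampling of excursions}\label{secexc}

We choose in this order a large power $R$ of $3$, the number $\Gamma=R^{12}$, a small $\delta>0$, and a large $L$. Let
\begin{equation}
\beta=\frac{\log R}{4\pi^2},\qquad h_j=(4L^6+33\beta j)^{1/3},\qquad a_j=M_0R^j ,
\end{equation}
where $M_j$ is the largest power of $3$ below $\log h_j$. The {\it blocks} of level $j$ are the cubes of side $a_j$ centered on $a_j\bbZ^3$. Each block is divided into $M_j^3$ cubic {\it cells} $\square$. We usually omit $j$, and use primes for the level $j+1$. If $X$ is a set of blocks, $X^+$ is the union of the blocks that belong to $X$ or touch it. Thus $B^+$ is a cube of side $3a$.

Constants $C,c$ are absolute, while $C_R$ may depend on $R$ and $\delta$. We write $f\lesssim f'$, or $f=\tO(f')$, if $|f|\le C_R(\log h)^Cf'$. A quantity is $o(1)$ if it is bounded by a function of $h$ that vanishes at infinity. We set
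$$
s(X)=a^{-2}\sum_{x\in X}\ell_x,\qquad \rho_\square=M^3s(\square),\qquad g(s)=h^{-7/2}(s+s^{7/2}),\qquad \hat g=\min(1,g),
$$
$$
(\pi_1,\pi_2,\pi_3)=(M^3h^{-2},h^{-2},h^{-3}),\qquad \pi(s)=\pi_1s+\pi_2s^2+\pi_3s^3 .
$$
Notice that
\begin{equation}\label{pig}
\pi(s)\le C(1+s/h)^2g(s)^{1/2}\ \text{ for all }s,\qquad \pi(s)\le Ch^{-1/40}g(s)^{1/2}\ \text{ for }s\le h^{0.9}.
\end{equation}

A path visits a finite set $U$ in a number of excursions. A {\it functional on $U$} is a function of the unordered family of these excursions. The list of their first and last sites is the {\it datum}. Given the datum and the rest of the path, the excursions are independent. The one from $x$ to $y$ has the law $\sP_{xy}$, restricted to paths in $U$ and divided by the Green function $G^U(x,y)$. We write $\bbE$ for this conditional expectation. Two functionals on $U$ are {\it equivalent} if they have the same expectation for every datum. In a product of functionals on disjoint sets, each factor can be replaced by an equivalent one without changing the integral over paths.

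\begin{lemma}\label{lemexc}
Let $U$ be a cube of side $3a$ or $5a$, and let $U^\circ$ consist of the sites at distance at least $a/4$ from its complement. Consider one excursion from $x$ to $y$, and let $k=\bbE s(U)$. Let $\varphi=G^U(x,\cdot)$ and $\psi=G^U(\cdot,y)/G^U(x,y)$, so that $\bbE\ell=\varphi\psi$.
\begin{itemize}
\item[(i)] $k\le C$, and $\bbE s(U)^p\le C^pp!\,k$.
\item[(ii)] On $U^\circ$, differences of $\varphi$ of order $0\le p\le3$ are at most $Ca^{-p}\min_{U^\circ}\varphi$. The same holds for $\psi$, and $\varphi\psi\le Ck/a$.
\item[(iii)] A cube of side $r$ in $U^\circ$ is visited with probability at most $Ckr/a$. Given a visit, the time spent in it is of order $r^2$ at most, with a uniform exponential tail. Its $p$-th moment is at most $(Cr^2)^{p-1}p!$ times its mean.
\end{itemize}
\end{lemma}

\begin{proof}
The heat kernel $p_t$ of $U$ is a product of three one-dimensional kernels. Since $|\sin n\theta|\le n|\sin\theta|$, the lowest eigenfunction gives $p_t$ up to a factor $2$ when $t\ge Ca^2$. Hence $\int tp_t\dd t\le Ca^2\int p_t\dd t$ for all pairs of sites, and Kac's moment formula gives (i). Item (ii) is the Harnack inequality with the difference estimates for positive harmonic functions \cite[Section 6.3]{LL}. Item (iii) follows from (ii), Kac's formula, and the bound $G^U(x,y)\le C/(1+|x-y|)$.
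\end{proof}

For a general datum on such a cube, let $s=s(U)$ and $k=\bbE s=\sum_ek_e$, the sum being over excursions. For $0\le\theta\le10^3/h$, independence and (i) give
\begin{equation}\label{sums}
\bbE s^p\le C_p(k+k^p),\qquad \bbE e^{-\theta s}\le e^{-0.9\,\theta k},\qquad \bbE\bigl[g(s)e^{-\theta s}\bigr]\ge c\,g(k)e^{-2\theta k}.
\end{equation}
The last bound also holds for $\hat g$. It follows from Chebyshev's inequality for large $k$, and from $se^{-\theta s}\ge s-\theta s^2$ for bounded $k$.

Call a block $b$ {\it irregular} if $s(b^+)>h^{0.9}$ and two adjacent cells of $b^+$ have densities $\rho_\square$ whose ratio exceeds $1+C_1/M$. Here $C_1$ is a large absolute constant.

\begin{lemma}\label{lemirr}
Let $U$ be the cube of side $5a$ around $b$, and let $\theta\le1/h$. For every datum,
$$
\bbE\bigl[\one_{b\ \rm irregular}\,e^{-9\theta s}\bigr]\le e^{-\sqrt h}\,\bbE\bigl[\hat g(s)e^{-2\theta s}\bigr].
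$$
\end{lemma}

\begin{proof}
The probability of irregularity is at most $\min(1,k)e^{-h^{0.8}}$. If $\bbE s(b^+)\le h^{0.9}/2$, this is Chernoff's bound. Otherwise all cells of $b^+$ have mean density at least $ch^{0.9}$, and adjacent means have ratio $1+O(1/M)$, by Lemma \ref{lemexc} (ii). A relative deviation $1/M$ then has probability at most $2\exp(-ch^{0.9}/M^3)$, by Bernstein's inequality. Now use \eqref{sums}, together with the Cauchy--Schwarz inequality if $k\ge1$.
\end{proof}

For a functional $F$ and a set $S$ of excursions, let $D_SF=\sum_{S'\subset S}(-1)^{|S\setminus S'|}F(S')$, so that $F=\sum_SD_SF$. We call $F$ a {\it polynomial} of degree $p$ if $D_SF$ vanishes unless $1\le|S|\le p$. A {\it reduced polynomial} is a sum $P=P_1+P_2+P_3$ with
$$
P_p=\sum_{|S|=p}P_p(S),\qquad [P_p]=\sup_S\frac{|P_p(S)|}{\prod_{e\in S}s(e)}<\infty .
$$
Here $a^2s(e)$ is the duration of $e$. To any $F$ we associate the reduced polynomial
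\begin{equation}
\caR F=\sum_{1\le|S|\le3}\bbE[D_SF]\prod_{e\in S}\frac{s(e)}{k_e}.
\end{equation}
It is equivalent to $F$ if $F$ is a polynomial of degree $3$.

\section{The renormalization map}\label{secmap}

We work on a torus whose side is a large multiple of all the scales involved. A {\it polymer} $X$ is a set of blocks that is connected for the relation $B^+\cap\tilde B^+\ne\emptyset$; it has $|X|$ elements. A {\it state} is a triple $(v,P,K)$. Here $v=(v_1,v_2,v_3)$ are complex numbers, $P(B)$ is a reduced polynomial on $B^+$, and $K(X)$ is a functional on $X^+$. They are covariant under the symmetries of the lattice of blocks. We set
$$
V(B)=M^{-3}\sum_{\square\subset B}\bigl(v_1\rho_\square+v_2\rho_\square^2+v_3\rho_\square^3\bigr),\qquad I(B)=e^{-V(B)},
$$
and extend $V$ additively and $I$ multiplicatively to unions of blocks. The {\it activity} $\caK(X)$ is $K(X)$ if $|X|\ge2$, and $\caK(B)=K(B)+I(B^+)P(B)$. The {\it weight} of the state is
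\begin{equation}\label{gas}
\sum_{\{X_i\}}I\Bigl(\text{complement of }\bigcup_iX_i^+\Bigr)\prod_i\caK(X_i),
\end{equation}
where the sets $X_i^+$ are disjoint. With $\caG(X)=g(s(X^+))\,e^{-s(X^+)/h}$, the norms are
$$
\|P\|=\max_p\frac{[P_p]}{\pi_p},\qquad \|K(X)\|=\sup\frac{|K(X)|}{\caG(X)},\qquad \|K\|=\sum_{X\ni B}\Gamma^{|X|}\|K(X)\|,
$$
$$
|(v,P,K)|=h^{-2}\max\bigl(|v_1|/\pi_1,\ |v_2|/\pi_2,\ |v_3|/\pi_3,\ \|P\|,\ \|K\|\bigr).
$$
The domain $\caD$ is the ball of radius $\delta h^{-2}$ around the state $v=(0,0,h^{-3})$, $P=K=0$.

\begin{proposition}\label{propmap}
There is an analytic map $\Phi:(v,P,K)\mapsto(v',P',K')$ on $\caD$ such that the new weight is obtained from the old one by regrouping terms and replacing activities by equivalent ones. It preserves real states. The pair $(v',P')$ is linear in $(v,P,K)$, and
\begin{align}
|v_p'-R^{3-p}v_p|&\le CR^{3-p}[P_p],\label{stepv}\\
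[P_p']&\le\frac CR[P_p]+C_R\Bigl(\frac{|v_p|}M\one_{p\ge2}+\sum_{q>p}M^{q-p}\bigl(|v_q|+[P_q]\bigr)+h^{-7/2}\|K\|\Bigr),\label{stepP}\\
\|K'\|&\le CR^{-1/2}\|K\|+C_R\bigl(\|P\|+\|K\|\bigr)^2+o(1).\label{stepK}
\end{align}
\end{proposition}

In particular $\|P'\|\le\frac14\|P\|+o(1)$ and $\|K'\|\le\delta/8$. The construction is local, so that $v$, $P$, and the activities of polymers that do not wind around the torus are the same as on $\bbZ^3$.

\begin{proof}
We write $b$ for old blocks and $B$ for new ones. Let $\sigma=s(b^+)$.

\smallskip\noindent{\it The new couplings.}
Let $O_p(b)$ and $O_p'(b)$ be the averages over $b$ of the $p$-th power of the density, taken in the old and in the new cells respectively, and normalized as at the old level. Then $V(b)=\sum v_pO_p(b)$, and $V'(B)$ is the sum over $b\subset B$ of $V'(b)=\sum R^{p-3}v_p'O_p'(b)$. Let also $\Lambda(b)=\sum(s(\tilde b)-s(b))$, summed over the six neighbors $\tilde b$ of $b$. Notice that $\sum_b\Lambda(b)=0$.

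Let $b\subset B$, and let $F$ be one of $P_p(b)$, $O_p(b)$, $O_p'(b)$, or $\Lambda(b)$ if $p=1$. If $S$ consists of exactly $p$ excursions in $B^+$, the Markov property gives
\begin{equation}\label{kernel}
\bbE D_SF=\sum_{x_i,y_i}f(x_1,y_1,\dots,x_p,y_p)\prod_{i=1}^p\varphi_i(x_i)\psi_i(y_i).
\end{equation}
The kernel $f$ does not depend on the datum. It is supported within distance $Ca$ of the center of $b$, which we take as the origin, and it has the symmetry of the cube. For $O_p$ and $O_p'$ it is positive, with mass $p!\,a^p$. For $P_p$, the sites $x_i,y_i$ are those visited just before and after the selected excursions in $b^+$. Comparison with $\sigma^p$ shows that its total variation is at most $C[P_p]a^p$.

Choose $\tau_p$ so that the kernel of $P_p-\tau_pO_p'$ has zero mass. Choose $\zeta$ so that the kernel of $P_1-\tau_1O_1'+\zeta\Lambda$ satisfies $\sum f(x,y)\,x\cdot y=0$. Then $|\tau_p|\le C[P_p]$ and $|\zeta|\le C[P_1]$. Define $v_p'=R^{3-p}(v_p-\tau_p)$ and
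\begin{equation}
Q(B)=\sum_{b\subset B}\bigl(P-V+V'+\zeta\Lambda\bigr)(b),\qquad P'(B)=\caR\Bigl(Q(B)+\sum_{b\subset B}K(b)\Bigr).
\end{equation}

Expand $\varphi_i,\psi_i$ in \eqref{kernel} around the origin, using Lemma \ref{lemexc} (ii) at the new level. For $P_p-\tau_pO'_p$ the terms of order $0$ and $1$ vanish. For $p=1$, after adding $\zeta\Lambda$, those of order $2$ vanish as well: by symmetry they are multiples of $\Delta\varphi=0$, of $\Delta\psi=0$, and of $\nabla\varphi\cdot\nabla\psi\sum f\,x\cdot y=0$. In all cases $|\bbE D_SF|\le CR^{-4}[P_p]\prod k_e$, and there are $R^3$ blocks $b$. The term $v_p(O_p'-O_p)$ vanishes for $p=1$. For $p\ge2$ it gains a factor $C_R/M$, because $\varphi\psi$ is almost constant on a cell. The coefficients of degree $p$ coming from terms of degree $q>p$ are bounded by Lemma \ref{lemexc} (iii). Finally, $D_SK(b)$ vanishes unless all the excursions of $S$ visit $b^+$, so the same lemma gives
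\begin{equation}\label{DK}
|\bbE D_SK(b)|\le h^{-7/2}\|K(b)\|\prod_{e\in S}\frac{Ck_e}R .
\end{equation}
This proves \eqref{stepv} and \eqref{stepP}.

\smallskip\noindent{\it The new activities.}
Multiply \eqref{gas} by $1=\prod_be^{\zeta\Lambda(b)}$, and expand around $I'(b)=e^{-V'(b)}$. The result is a sum over families of the following {\it objects}:
$$
I(b)-I'(b),\qquad e^{\zeta\Lambda(b)}-1,\qquad I(b^+)P(b),\qquad K(X).
$$
Their {\it cores} are $b$, $\emptyset$, $b^+$, $X^+$. The cores in a family are disjoint, and each block outside the cores carries the factor $I'(b)$.

Each object receives an {\it anchor}, which is a new polymer. For the first three kinds it is the new block containing $b$. If $|X|\le R/10$, we split $K(X)$ into $|X|$ equal parts, one for each $b\in X$, and anchor them in the same way. Otherwise the anchor is the set of new blocks that meet $X$; it has at most $C|X|/R$ elements. Let $\tilde\caK(U)$ be the sum over the families whose anchors have union $U$, including the factors $I'(b)$ inside $U^+$. The weight now has the form \eqref{gas} with $I'$ and $\tilde\caK$. We define
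\begin{equation}
K'(U)=\caG'(U)\,\frac{\bbE\bigl[\tilde\caK(U)-\one_{|U|=1}I'(U^+)P'(U)\bigr]}{\bbE\,\caG'(U)},
\end{equation}
the expectations being given the datum on $U^+$. Then $\caK'$ is equivalent to $\tilde\caK$.

\smallskip\noindent{\it Several objects, and large polymers.}
Let $\varepsilon=C_R(\|P\|+\|K\|)+o(1)$. Because of the cubic term, $|I(b)|$ and $|I'(b)|$ are at most $Ce^{-100s(b)/h}$. Likewise $|I'(Y)|\le Ce^{-100s'(Y)/h}$ for every union $Y$ of old blocks inside a new block. We claim that an object of the first three kinds is bounded by
\begin{equation}\label{object}
\Bigl(\varepsilon\,\hat g(\sigma)^{1/2}+e^{CM^3}\one_{b\ \rm irregular}\Bigr)\exp\Bigl(-\frac{s(\text{core})}{2h}+\frac\sigma{h^{3/2}}\Bigr).
\end{equation}
For the second and third kinds this follows from $|\zeta|\le C\pi_1$ and \eqref{pig}. For the first, use $|I-I'|\le|V-V'|\max(|I|,|I'|)$. If $\sigma\le h^{0.9}$, the bound $|V-V'|\lesssim\pi(\sigma)$ suffices. If $\sigma>h^{0.9}$ and $b$ is not irregular, the densities are comparable throughout $b^+$ and almost constant on each new cell, so $|V-V'|\le\varepsilon\pi(\sigma)$. This proves the claim. We also have $|K(X)|\le C\|K(X)\|\,\hat g(s(X^+))e^{-s(X^+)/2h}$.

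Let $s'=s'(U^+)$. In any family, the exponential factors and the factors $I'(b)$ have a product below $C^{|U|}e^{-99s'/h}$. Expand the product of the brackets in \eqref{object}. If $n\ge1$ indicators occur, at least $n/9^3$ of them belong to blocks whose cubes of side $5a$ are disjoint. We bound all factors $\hat g$ by $1$, and apply Lemma \ref{lemirr} in these cubes with $\theta=1/(R^2h)$. Each indicator then contributes at most $e^{-c\sqrt h}$, and one factor $\hat g$ is recovered. If no indicator occurs and there are two objects or more, one factor $\hat g$ is present from the start. In both cases $\hat g\le R^7g(s')$.

The expectation of such a family is therefore at most $R^7C^{|U|}\bbE\caG'(U)$ times the product of the sizes, $\varepsilon$ or $C\|K(X)\|$, of its objects. The sum of $(C\Gamma)^{|\text{anchor}|}\times\text{size}$, over the objects whose anchor contains a given block, is at most $C_R\varepsilon$. Summing over spanning trees, we find that families of several objects contribute $C_R\varepsilon^2$ to $\|K'\|$. The same is true with $2\Gamma$ instead of $\Gamma$ in the new norm. The single objects $K(X)$ with $|X|\ge2$ contribute at most $CR^{10}\Gamma^{-1}\|K\|$.

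\smallskip\noindent{\it One small object.}
There remain the single objects attached to blocks $b\subset B$, with $U=\{B\}$. Let $k=\bbE s'$. Replace the first three kinds by
$$
I'(b)\,(V'-V)(b),\qquad \zeta\Lambda(b),\qquad I'(b^+)P(b).
$$
The estimates used for \eqref{object}, taken to second order, bound each error, with its factors $I'$, by $C(\varepsilon^2\hat g(\sigma)+e^{CM^3}\one_{b\ \rm irregular})e^{-90s'/h}$. These errors are treated as above. After subtracting $I'P'$ we are left with
\begin{equation}\label{linear}
I'(B^+)\,(Q-\caR Q)+\sum_{b\subset B}\bigl(I'(B^+\setminus b^+)K(b)-I'(B^+)\caR K(b)\bigr).
\end{equation}

The polynomial $Q-\caR Q$ has mean zero and is $\tO(\pi(s'))$. If $k\le h^{0.9}$, we use $|I'(B^+)-1|\lesssim\pi(s')$; the first term of \eqref{linear} has expectation $\tO(\bbE\pi(s')^2)=o(g(k))$. If $k>h^{0.9}$, notice that removing an excursion $e$ changes $Q-\caR Q$ by $\tO(s'(e)\pi(s')/s')$. By the Efron--Stein inequality its variance is $\tO(\pi(k)^2/k)$. The Cauchy--Schwarz inequality and \eqref{sums} then give the bound $o(1)\,g(k)e^{-2k/h}$.

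Consider a term of the sum in \eqref{linear}. If $k\le R$, the factors $I'$ can be replaced by $1$, with error $o(g(k))$. Summing \eqref{DK} over $|S|\ge4$ gives $C\|K(b)\|h^{-7/2}(k/R)^4$. If $k>R$, both $K(b)$ and $\caR K(b)$ have $L^2$ norm at most $C\|K(b)\|(k/Rh)^{7/2}$, and they come with a factor $Ce^{-100s'/h}$. In both cases the expectation is at most $(CR^{-7/2}\|K(b)\|+o(1))\,\bbE\caG'(B)$, by \eqref{sums}. Summing over $b$ proves \eqref{stepK}. All the sums converge uniformly on $\caD$, so $\Phi$ is analytic.
\end{proof}

\section{The first step}\label{secfirst}

We now bring the weight \eqref{defW} into the form \eqref{gas}. The second part of the next lemma compares $\bbZ^3$ with a complete bipartite graph, as in \cite{GT}.

\begin{lemma}\label{lemgas}\hfill
\begin{itemize}
\item[(i)] Let $|\kappa|\le1/5$ and $|\arg\alpha_x|\le1/4$. On any finite graph of degree at most $6$ we have $\Xi(\alpha)\ne0$. Deleting an edge $xy$ changes $\log\Xi$ by at most $C\min(1,|\alpha_x|)\min(1,|\alpha_y|)$.
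\item[(ii)] On $\bbZ^3$, with $\kappa=1/6$ and $\alpha\ge0$, we have $\log\Xi(\alpha)\le\sum_x\bigl(\alpha_x-c\min(\alpha_x^3,\alpha_x)\bigr)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\vartheta=\arcsin\frac15$, and allow $|\arg\alpha_x|\le\frac14+(6-\deg x)\vartheta$. Let $r_x$ be the ratio of the terms of $\Xi$ that contain $x$ to those that do not. We show by induction on the number of vertices that $|\arg r_x|\le\frac14+6\vartheta<\frac\pi2$, which implies $\Xi\ne0$. Delete $x$, and multiply the activities of its neighbors by $1+\kappa$ one at a time. This gives $r_x=\alpha_x\prod_y(1+\kappa\tilde r_y/(1+\tilde r_y))$, where the ratios $\tilde r_y$ are covered by the induction hypothesis. Since $|\tilde r_y/(1+\tilde r_y)|\le1$, the claim follows. Adding an edge multiplies $\Xi$ by $1+\kappa\frac{r_x}{1+r_x}\frac{\tilde r_y}{1+\tilde r_y}$, and (i) is proved.

For (ii), sum over the odd sites, and apply the generalized H\"older inequality \cite{Fin}; each even site occurs in six factors. A second application of H\"older's inequality yields
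$$
\Xi(\alpha)\le\prod_{\text{edges }xy}F(\alpha_x,\alpha_y)^{1/36},\qquad F(\alpha,\alpha')=\sum_{i,j}q_{ij}\frac{(6\alpha)^i}{i!}\frac{(6\alpha')^j}{j!},
$$
where $q_{ij}=\binom6i\binom6j\,i!\,j!\,6^{-i-j}(7/6)^{ij}$. The part of $F$ of degree $m$ is $(6\alpha+6\alpha')^m/m!$ times a binomial average of $q_{i,m-i}$. For fixed $i+j$, $q_{ij}$ decreases with $|i-j|$, so this average is largest when $\alpha=\alpha'$. It then equals $1$ for $m\le2$ and $95/96$ for $m=3$. It is below $0.96$, $0.90$, $0.80$ for $m=4,5,6$. For $m\ge7$ all $q_{ij}$ are at most $q_{34}<0.99$. As $F$ is a polynomial, (ii) follows.
\end{proof}

\begin{proposition}\label{propfirst}
Let $z,\kappa,\lambda$ be complex, and define at level $1$
\begin{equation}\label{initial}
v_1=a_1^2\Bigl(\lambda+\frac{1-z}{L^2}\Bigr),\qquad v_2=a_1\frac{z^2(1-6\kappa)}{2L^4},\qquad v_3=\frac{z^3\bigl(1+18\kappa^2-3(1-6\kappa)^2\bigr)}{6L^6}.
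\end{equation}
Assume that $a_1^2|\lambda|,|v_1|\le\delta\pi_1$ and $|v_2|\le\delta\pi_2$. Then the operations of Proposition \ref{propmap} turn $W$ into the weight of a state $(v,P,K)$ of level $1$. It is analytic in the parameters, and $|h^3v_3-1|+\|P\|+\|K\|=o(1)$.
\end{proposition}

\begin{proof}
At level $0$ the cells are sites and $a=M$. We have $|1-6\kappa|\le C/a$ and $|z-1|+L^2|\lambda|\lesssim1/h$. Let $\alpha=\ell/L^2$. For a set $Y$ of blocks, let $\phi_Y=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}\log\Xi(z\alpha\one_{Y'})$. It vanishes unless $Y$ is connected. If $|Y|\ge2$ and $\bar\alpha$ is the maximum of $\alpha$ on $Y$, Lemma \ref{lemgas} (i) gives
\begin{equation}\label{surface}
|\phi_Y|\le C^{|Y|}a^2\min(1,\bar\alpha^2).
\end{equation}

Call $Y$ large if two of its blocks do not touch. Then $\phi_Y$ vanishes to order $ca|Y|$ in $\kappa$, and to order at least $4$ in the activities. The Mayer series of $\log\Xi$ converges for small complex activities. The Schwarz lemma therefore gives $|\phi_Y|\le a^Ce^{-ca|Y|}\hat g(s(Y))$. We treat $e^{\phi_Y}-1$ as an object with empty core, anchored like $K(Y)$. The rest of $W$ is $\prod_be^{\phi(b)}$, where
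$$
\phi(b)=-(1+\lambda L^2)\sum_{x\in b}\alpha_x+\sum_{Y\ni b,\ Y\text{ not large}}\frac{\phi_Y}{|Y|}.
$$
The remaining objects are $e^{\phi(b)}-I'(b)$, with core $b$.

Let $q(b)$ be the sum of $V'(b)$ and of the Taylor polynomial of $\phi(b)$ of degree $3$ in $\alpha$. The couplings \eqref{initial} are the first three Mayer coefficients, so $q(b)$ has no linear term. Its terms of degree $p=2,3$ are differences of monomials at sites within distance $C_R$, apart from $O(a^2)$ monomials near the boundary of $b$. Their coefficients in $\ell$ are $O(h^{-p})$. We set $Q(B)=\sum_{b\subset B}q(b)$ and $P'=\caR Q$. By Lemma \ref{lemexc}, the terms of degree $p$ contribute $C_Rh^{-p}/a$ to $[P_p']$. The quadratic terms contribute $C_Ra^2h^{-2}$ to $[P_1']$, and the cubic terms $\tO(h^{-3})$ to $[P_1']$ and $[P_2']$. Hence $\|P'\|=o(1)$.

It remains to check \eqref{object} and its second order version, with $\varepsilon=o(1)$ and with $q$ in place of $V'-V$. Let $y=\sigma/h$. We always have ${\rm Re}\,\phi(b)\le Ca^3-\frac12\sum_{x\in b}\alpha_x$, which covers irregular blocks. If $\sigma\le h^{0.9}$, then $q\lesssim\pi(\sigma)$, and the Taylor remainder is $\tO(y^4)=o(g(\sigma))$. Otherwise $\alpha_x$ is of order $y/a$ throughout $b^+$, with relative differences $O(1/a)$ between neighbors. If $y\le a^{1/10}$, we get $|q|\le C_R(y^2+y^3)/a$, and the remainder is at most $Cy^4/a$. If $y>a^{1/10}$, Lemma \ref{lemgas} (ii) and \eqref{surface} give
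$$
{\rm Re}\,\phi(b)\le-c\min(y^3,a^2y)+C\min(y^2,a^2)+o(y).
$$
The last two terms include the cost of changing $|\kappa|$ into $1/6$ and $|z|$ into $1$. In this case $e^{\phi(b)}$, $I'(b)$ and $I'(b)q(b)$ are all $o(e^{-100y})$. The proof of \eqref{stepK} now gives $\|K'\|=o(1)$.
\end{proof}

\section{The theta point}\label{sectheta}

We first compute $\Phi$ to second order, on $\bbZ^3$. Let $G=(-\Delta)^{-1}$. We use that $G(x)=(4\pi|x|)^{-1}+O(|x|^{-3})$, with differences of order $p$ bounded by $C_p|x|^{-1-p}$ \cite{LL}. On paths that visit a given finite set, let $\sP_\infty$ be the limit of $\sP_{xy}/(aG(x)G(y))$ as $x,y\to\infty$. It is a multiple of the interlacement measure of \cite{Szn}. The {\it moments} of a functional are
$$
m_p(F)=\frac1{p!}\int D_SF\ \dd\sP_\infty^{\otimes p}\qquad(p=1,2,3),
$$
where $S$ is the set of the $p$ paths. Equivalent functionals have the same moments. Moreover $m_p(O_p)=1$, $m_p(\Lambda)=0$, and $m_p'=R^{-p}m_p$.

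Let $A(B)=P(B)-V(B)$. We identify $A$ with $(v,P)$, and write $[A]=\sum_p(|v_p|+[P_p])$. Define
$$
\tilde A(B)=Q(B)-V'(B)=\sum_{b\subset B}(A+\zeta\Lambda)(b),\qquad \caL A=\caR Q-V' .
$$
Both are linear in $A$, and they are equivalent. Hence $m_p'(\caL A)=R^{3-p}m_p(A)$, and the following sum has finitely many nonzero terms:
$$
\caB_p(A,A^*)=R^{p-3}\sum_{\tilde B}m_p'\bigl(\tilde A(B)\tilde A^*(\tilde B)-\caL A(B)\,\caL A^*(\tilde B)\bigr)\lesssim[A][A^*].
$$
Write $B\sim\tilde B$ if $B^+$ meets $\tilde B^+$. The total moments of a state are
$$
\bfm_p=m_p\Bigl(A(B)+\sum_{X\ni B}\frac{K(X)}{|X|}-\frac12\sum_{\tilde B\sim B}P(B)P(\tilde B)\Bigr).
$$

\begin{lemma}\label{lemsecond}
On $\caD$ we have $\bfm_p'=R^{3-p}\bigl(\bfm_p+\frac12\caB_p(A,A)\bigr)+\caE_p$, where $\caE_p$ is analytic and $\caE_p\lesssim[A]h^{-7/2}$.
\end{lemma}

\begin{proof}
Count $A$ as first order and $K$ as second order. The objects are bounded by $\tO([A])$, or by $h^{-7/2}\|K(X)\|$, times a polynomial in the local times. Terms of order three or more therefore have moments $\tO([A]h^{-7/2})$. To sum them, use these bounds on at most three factors and \eqref{object} on the others; the parts with an irregular block are $O(e^{-c\sqrt h})$.

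The first order part of $\tilde\caK(U)/I'(U^+)$ is $Q(B)$. Its second order terms, collected over all $U$, are a rearrangement of
$$
\sum_XK(X)+\frac12\sum_{B\sim\tilde B}Q(B)Q(\tilde B)-\frac12\sum_{b\sim\tilde b}P(b)P(\tilde b).
$$
Indeed, consider the products in $\frac12\sum QQ$ that do not come from two distinct objects with disjoint cores. The squares of $V'-V$ and of $\zeta\Lambda$, and the products $P(b)(V'-V)(b^+)$, are supplied by single objects. The others are subtracted in the last sum.

Next, $K'$ is equivalent to $\tilde\caK-I'P'$, where $I'=1-V'$ and $P'=\caR Q$ up to second order. Up to $\caE_p$, the difference $\bfm_p'-R^{3-p}\bfm_p$ is thus the moment of
$$
\frac12\sum_{\tilde B\sim B}\bigl(Q(B)Q(\tilde B)-\caR Q(B)\,\caR Q(\tilde B)\bigr)-V'(B^+)\,(Q-\caR Q)(B).
$$
This moment equals $\frac12R^{3-p}\caB_p(A,A)$.
\end{proof}

We say that $A$ has {\it order} $q$ if $m_p(A)=0$ for all $p<q$. The map $\caL$ preserves the order. The next lemma shows that $\caB_p$ is a universal term plus a telescoping one.

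\begin{lemma}\label{lemlog}
Let $A,A^*$ have orders $q,q^*\le3$, with $q+q^*=p+3$. There are bilinear forms $S_p(A,A^*)\lesssim[A][A^*]$ at each level such that
$$
\caB_p(A,A^*)=S_p(A,A^*)-R^{p-3}S_p'(\caL A,\caL A^*)+\tfrac14\beta\,n_{qq^*}\,m_q(A)\,m_{q^*}(A^*),
$$
where $n_{13}=0$, $n_{22}=8$, $n_{23}=48$, and $n_{33}=264$.
\end{lemma}

\begin{proof}
Label blocks by $x\in\bbZ^3$. We first show that
\begin{equation}\label{ope}
m_p\bigl(A(0)A^*(x)\bigr)=n_{qq^*}\,m_q(A)\,m_{q^*}(A^*)\,(4\pi|x|)^{-3}+\tO\bigl([A][A^*]\,|x|^{-4}\bigr).
\end{equation}
Replace $A$ and $A^*$ by equivalent reduced polynomials. Their product is a sum over selected excursions in the two cubes, and each of the $p$ paths joins some of them by Green functions. Call a maximal run of selected excursions in one cube a segment. Summing over everything inside $r$ segments of the first cube, we obtain a kernel $f_r$ on their $2r$ ends. It has the symmetry of the cube, total variation $\tO([A]a^r)$, and mass $r!\,a^rm_r(A)$.

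If there are $r$ and $r^*$ segments in the two cubes, they are joined by $3+(r-q)+(r^*-q^*)$ long Green functions, each of order $1/|x|$. When $r<q$, the kernel $f_r$ has no mass and no first moments, and Taylor expansion gains $|x|^{-2}$. If moreover only one end is joined, it gains $|x|^{-3}$, because $G$ is harmonic. If no end is joined, the term vanishes. It follows that all terms with $(r,r^*)\ne(q,q^*)$ are $O(|x|^{-4})$. The only delicate case is $r=q-2$; then either one end at most is joined, or $r^*>q^*$.

This gives \eqref{ope}, where $n_{qq^*}$ is the number of ways to arrange $q+q^*$ labeled segments into $p$ oriented chains that alternate between the cubes. We have $n_{13}=0$ and $n_{22}=8$. Chains of lengths $(4,1)$ and $(3,2)$ give $n_{23}=24+24$. Lengths $(4,1,1)$, $(3,2,1)$, $(2,2,2)$ give $n_{33}=72+144+48$.

The sum of \eqref{ope} over $|x|\le N$ is $S^0+\gamma_0\log N$ up to a term that vanishes as $N\to\infty$. Here $\gamma_0=n_{qq^*}m_qm_{q^*}/16\pi^2$ and $S^0\lesssim[A][A^*]$. Restrict the sum defining $\caB_p$ to $|\tilde B|\le N$. This is a ball of radius $RN$ in old blocks. Without the terms $\zeta\Lambda$ we therefore obtain $S^0-R^{p-3}S^{0\prime}+\gamma_0\log R$, as required.

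To treat $\zeta\Lambda$, let $F$ be any polynomial. By the same expansion, $m_p(F(0)s(x))$ is a constant plus $2p\,m_p(F)/4\pi|x|$, up to terms whose differences are $O(|x|^{-3})$. Summation by parts gives $\sum_xm_p(F(0)\Lambda(x))=-2p\,m_p(F)$. The additional terms in $\caB_p$ are thus $-2p\,\zeta(A)\,m_p(A^*)$ and the symmetric one. The first vanishes unless $q^*=p$, that is, unless $A$ has order $3$. Let $d(A)$ be $\sum f_1(x,y)\,x\cdot y$, normalized by $d(\Lambda)=1$. It is the same for equivalent polynomials, since it can be read from the behavior of $\int A\,\dd\sP_{xy}$ at large $x,y$. When $m_1(A)=0$ it does not depend on the origin, and $d'(\caL A)=d'(\tilde A)=d(A)+\zeta(A)$. The lemma holds with $S_p=S^0+2p\,(d(A)m_p(A^*)+d(A^*)m_p(A))$.
\end{proof}

Let $A^\circ$, respectively $A^\times$, be obtained from $A$ by changing $(v_1,v_2)$, respectively $v_1$, so as to have order $3$, respectively $2$. Define
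$$
w_j=-\bfm_3-\tfrac12S_3(A_j^\circ,A_j^\circ),\qquad \epsilon_j=h_j^{-7/2}+2^{-j}h_j^{-2}.
$$
Notice that $\sum_j\epsilon_j(\log h_j)^C$ is small when $L$ is large.

\begin{proposition}\label{proptheta}
There are real $z_\theta,\kappa_\theta$ whose orbit, with $\lambda=0$, stays in $\caD$ at all levels. Its distance to the center of $\caD$ is $o(h^{-2})$. It satisfies $[A_j]\lesssim h_j^{-3}+\epsilon_j$ and $[A_j-A_j^\circ]\lesssim\epsilon_j$. As $j\to\infty$, $1/w_j=33\beta j+O(j^{0.9})$.
\end{proposition}

\begin{proof}
Consider a real orbit that stays in $\caD$ up to level $J$. Then $\|P\|+\|K\|=o(1)$, by Propositions \ref{propmap} and \ref{propfirst}. Let $\vartheta_j=h_j^{-2}(2^{-j}+2^{j-J})$. We have $m_p(A_{j+1})=R^{3-p}m_p(A_j)+\tO(h^{-7/2})$. Iterating backwards for $p=1,2$, we get
$$
[A_j-A_j^\circ]\lesssim|m_1(A_j)|+|m_2(A_j)|\lesssim h_j^{-7/2}+\vartheta_j .
$$
Furthermore,
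\begin{equation}\label{vm}
v_p=-m_p(A)+O([P_p])+\sum_{q>p}O\bigl(M^{q-p}(|v_q|+[P_q])\bigr).
\end{equation}
Insert this in \eqref{stepP}, first for $p=2$ and then for $p=1$. This gives $[A_j]\lesssim h_j^{-3}+\vartheta_j$. Lemmas \ref{lemsecond} and \ref{lemlog} now yield
$$
w_{j+1}=w_j-33\beta w_j^2+\tO\bigl(h_j^{-13/2}+h_j^{-2}\vartheta_j\bigr).
$$
Since $w_j=v_3+o(h^{-3})$ is of order $h_j^{-3}$, the increments of $1/w_j$ are $33\beta+\tO(h_j^{-1/2}+h_j^4\vartheta_j)$. Hence $1/w_j=1/w_1+33\beta(j-1)+\tO(h_j^{5/2})$. In particular $h^3v_3=1+o(1)$ up to level $J+1$.

Now prescribe real $v_{p,j}$ with $|v_{p,j}|\le\delta\pi_p$, for $p=1,2$ and $j\le J$, and put $v_{p,J+1}=0$. The values at $j=1$ determine $z$ and $\kappa$. Generate $(v_3,P,K)$ by applying $\Phi$ with the prescribed values, projecting $v_3$ onto its allowed interval if necessary. The map $v_{p,j}\mapsto R^{p-3}v_{p,j+1}+\tau_{p,j}$ sends the box of prescribed values continuously into itself, since $\tau_p=o(\pi_p)$. It has a fixed point by Brouwer's theorem. By the first part of the proof the projection never acts, and the fixed point is an orbit. Let $J\to\infty$ along a subsequence. The same backward recursion shows that $v_p=o(\pi_p)$ for $p=1,2$.
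\end{proof}

By \eqref{initial}, $\kappa_\theta\to1/6$ as $L\to\infty$. We turn to the neighboring orbits. In the next statement $L$ is fixed, constants may depend on it, and $J\to\infty$.

\begin{proposition}\label{propnear}
There are numbers $e_\theta$ and $Y,Z_\eta,Z_\lambda>0$, and a sequence $y_j\sim-YR^jj^{-4/11}$, with the following property. Let $\kappa=\kappa_\theta+t$ and $z=z_\theta(1-e_\theta t-\eta)$, and let $\lambda$ be complex. Put $u_j=ty_j$ and $\sfb_j=R^{2j}(|\eta|+|\lambda|+t^2j^{3/11})$, and assume $\sfb_J\le h_J^{-12/5}$. Then the orbit stays in $\caD$ up to level $J$. With $u=u_J$, $w=h_J^{-3}$ and $E=u^2/w$, we have at that level
\begin{equation}\label{mass}
v_1=R^{2J}(Z_\eta\eta+Z_\lambda\lambda)-E/9+o(\sfb_J)+\tO(|u|+w).
\end{equation}
If $\sfb_J\le h_J^{-14/5}$, we also have $[P_1]\lesssim|u|+w$, $\|K\|=o(1)$, and
$$
|v_2-u|+[P_2]=o(u)+\tO(w),\qquad |v_3-w|+[P_3]=o(w).
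$$
\end{proposition}

\begin{proof}
Let $\xi=(\dot v,\dot P,\dot K)$ be a tangent vector at the orbit of Proposition \ref{proptheta}, and let $\xi'=D\Phi\,\xi$. The bounds \eqref{stepv} and \eqref{stepP} apply to it. Cauchy's estimate gives $\|\dot K'\|\le\frac14h^2|\xi|$. Let $|\xi|_\perp=|((0,\dot v_2,\dot v_3),\dot P,h^{-1/4}\dot K)|$. Since $\dot v_1$ does not occur in \eqref{stepP},
\begin{equation}\label{perp}
|\xi'|_\perp\le CR\,|\xi|_\perp+\tO(h^{-1/4})\,|\dot v_1| .
\end{equation}
Define the linear forms
$$
\sx(\xi)=-D\bfm_1\,\xi-S_1(A^\circ,\dot A),\qquad \sy(\xi)=-D\bfm_2\,\xi-S_2(A^\circ,\dot A^\times).
$$
They equal $-m_1(\dot A)$ and $-m_2(\dot A)$ up to $\tO(h^{-3/2}|\xi|)$. Also $\dot v_1-\sx\lesssim|\xi|_\perp+h^{-2}|\sx|$. By Cauchy's estimate, the first two derivatives of $\caE_p$ are $\tO(h^{-7/2})$ and $\tO(h^{-3/2})$. Lemmas \ref{lemsecond} and \ref{lemlog} therefore give
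\begin{equation}\label{xy}
\sx'=R^2\sx+\tO(\epsilon_j|\xi|),\qquad \sy'=R(1-12\beta w_j)\,\sy+\tO\bigl(\epsilon_j|\xi|+h^{-2}|\sx|\bigr).
\end{equation}

Suppose that $\xi$ comes from a variation of $(z,\kappa)$, or of $\lambda$. Let $n=\max_{p\le2}|\dot v_p|/\pi_p$. The conditions $\|\dot K\|\le n$ and $h^3|\dot v_3|+\|\dot P\|=o(n)$ hold at level $1$, by Proposition \ref{propfirst} and Cauchy's estimate. They persist, because $n$ grows by a factor $R/2$ at least. With \eqref{vm} they imply
\begin{equation}\label{cone}
\dot v_1=\sx+o(n\pi_1),\qquad \dot v_2=\sy+o(n\pi_2),\qquad |\xi|\lesssim|\sx|+|\sy| .
\end{equation}
By \eqref{xy}, the inequality $|\sx|>|\sy|$ persists too. It holds for the derivatives in $\eta$ and in $\lambda$, so that $R^{-2j}\sx$ has positive limits $Z_\eta$ and $Z_\lambda$ for these.

The directions in the plane $(z,\kappa)$ with $|\sx|\le|\sy|$ at level $j$ form a decreasing sequence of nonempty compact sets. A direction in their intersection has $\dot\kappa\ne0$. We normalize it to $\dot\kappa=1$, which defines $e_\theta$, and we call its images $\sfe_j$. Iterating \eqref{xy} backwards gives $\sx(\sfe_j)\lesssim\epsilon_j|\sy(\sfe_j)|$. Let $y_j=\sy(\sfe_j)$. It is negative, by \eqref{initial}. Since $12\beta w_j=\frac4{11j}+O(j^{-1.1})$, it has the stated asymptotics.

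Write the difference between the two orbits as $\xi_j=t\sfe_j+\sff_j+\sfr_j$, where $\sff_j$ is the linear response to $(\eta,\lambda)$. Then $|t\sfe_j|\lesssim|u_j|$, $|\sff_j|\lesssim\sfb_j$, and $\sfr_1$ is quadratic in the parameters. The remainder $\sfr_j$ obeys \eqref{perp} with an additional term $\tO(h^2|\xi_j|^2)$. Let $\delta\bfm_1$ and $\delta A$ be the differences between the orbits. Let $\dot A$ be the polynomial part of $t\sfe_j$, and
$$
\tilde\sx_j=-\delta\bfm_1-S_1(A^\circ,\delta A)-\sx(t\sfe_j+\sff_j)-\tfrac12S_1(\dot A^\times,\dot A^\times).
$$
As $\bfm_1$ is a quadratic function of the state, $\tilde\sx_j=\sx(\sfr_j)+\tO(|\xi_j|^2)$. We expand Lemma \ref{lemsecond} to second order and subtract the linearized equation. Lemma \ref{lemlog} with $q=q^*=2$ then gives
\begin{equation}\label{xtilde}
\tilde\sx_{j+1}=R^2(\tilde\sx_j-\beta u_j^2)+\tO\Bigl(\epsilon_j|\sfr_j|+h^{-3/2}u_j^2+\bigl(|u_j|+\sfb_j+|\sfr_j|\bigr)\bigl(\sfb_j+|\sfr_j|\bigr)\Bigr).
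\end{equation}

Assume inductively that $|\sfr_i|\le h_J^{1/100}\sfb_i$ for $i<j$. Notice that $u_i^2\lesssim h_i^{-3}\sfb_i$ and $|\sfr|\lesssim|\sx(\sfr)|+h^{1/4}|\sfr|_\perp$. Since $\epsilon_i$ is summable, \eqref{perp} and \eqref{xtilde} yield
$$
|\sfr_j|\lesssim R^{2j}t^2j^{3/11}+h_J^{-1/10}\sfb_j,\qquad |\sff_j+\sfr_j|_\perp\lesssim h_j^{-1/4}\sfb_j .
$$
This closes the induction. Summing \eqref{xtilde} again, we obtain
$$
\tilde\sx_J=-\beta\sum_{j<J}R^{2(J-j)}u_j^2+o(\sfb_J)=-\tfrac{11}3\beta Ju^2+o(\sfb_J).
$$
Since $33\beta J\sim1/w$, this proves \eqref{mass}. The other claims follow from Proposition \ref{proptheta}, from \eqref{cone} and the conditions preceding it for $\sfe_J$, and from the bound on $|\sff_J+\sfr_J|_\perp$.
\end{proof}

\section{The marks}\label{secmarks}

Fix a real orbit as in Proposition \ref{propnear}. Let $B_1,\dots,B_n$ be blocks of level $J$ at mutual distance at least $\sqrt{h_J}\,a_J$. We show that \eqref{defZ}, on the torus, can be computed at level $J$.

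A functional may now depend on some of the marks. The mark $i$ is a time at which the path is in $B_i$. At level $j$ it is integrated with respect to the time in units $a_j^2$, and the functional is a density for this measure. In a product, each mark is assigned to exactly one factor, and the assignments are summed. The datum also records the ordered list of marks on each excursion. Replacing an activity by an equivalent one then preserves \eqref{defZ}. A loop that lies inside $U^+$ and carries all $n$ marks is one more datum. With fewer marks such a loop does not contribute, and we give it activity zero.

We write $F^\bullet$ for the part of $F$ with one mark. In this section and the next, a dot denotes $\partial_\lambda$. At level $0$, a mark is the constant factor $a_0^2$. At higher levels we put
$$
V^\bullet=-(\dot v_1+\dot v_2\rho_\square+\dot v_3\rho_\square^2),\qquad I^\bullet=-V^\bullet I,
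$$
where $\square$ is the cell of the mark. Likewise $(\zeta\Lambda(b))^\bullet$ is $-\dot\zeta$ times the coefficient, in $\Lambda(b)$, of the block of the mark; its sum over $b$ is zero. With these choices we repeat the constructions of Sections \ref{secmap} and \ref{secfirst}. In the definitions of $\caR$ and $[P_p]$, the marked excursion belongs to $S$, and its factor is omitted. The function $\caG$ is replaced by $\caG/s$ when there is one mark, and by $e^{-s/h}$ when there are several.

\begin{lemma}\label{lemmarks}
We have $\dot v_1>0$. Divide the weight of level $J$ by $\dot v_1$ for each mark. Then a mark in a block $B$ outside the sets $X_i^+$ contributes a factor $1+\tO(h^{-1/4})(1+s(B))^2$. The activities with marks satisfy
$$
|\caK(X)|\le\varkappa^\bullet(X)\,(1+s(X^+))^3e^{-s(X^+)/h},\qquad \sum_{X\ni B}\Gamma^{|X|}\varkappa^\bullet(X)\lesssim h^{-1/4}.
$$
\end{lemma}

\begin{proof}
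Consider first one mark, constrained to a set $B_*$ that is either some $B_i$ or the whole torus. Norms are suprema over these cases and over positions. For polymers with $X^+\subset B_*$, the integral of $P^\bullet$ over the mark is $-\dot P$, and that of $K^\bullet$ is equivalent to $-\dot K$. This follows by induction: it holds for $V$ and $\zeta\Lambda$, the rule for products is Leibniz's rule, and $\caR$ commutes with the integration. In particular $|\dot\tau_p|\le C[P_p^\bullet]$ and $|\dot\zeta|\le C[P_1^\bullet]$. We claim that $\xi=(\dot v,P^\bullet,K^\bullet)$ satisfies \eqref{perp}.

Given the site of its mark, the marked excursion in $B^+$ consists of two independent paths. Their local times have the exponential tails of Lemma \ref{lemexc}. Hence Lemma \ref{lemirr} remains true, with $1$ in place of $\hat g$. The site of the mark has law proportional to $\varphi\psi\one_{B_*}$, and $B_*\cap B^+$ contains a new block. By Lemma \ref{lemexc} (ii), the mark lies in a given $b^+$ with probability at most $CR^{-3}$. The change of time unit brings a factor $R^2$.

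Without any cancellation, \eqref{kernel} now bounds the contribution of the terms of degree $p$ to $[P_p^{\bullet\prime}]$ by $CR^{3-p}([P_p^\bullet]+|\dot v_p|)$. This suffices for $p=2,3$. For $p=1$, $\dot v_1$ cancels. If $b^+\subset B_*$, the kernel of the remaining terms has zero mass, because this mass is the derivative of the unmarked one. These blocks gain a factor $C/R$. Only $CR^2$ blocks lie at the boundary of $B_*$. The total is $CR[P_1^\bullet]$. The other terms in \eqref{stepP} are unchanged.

We turn to $K^{\bullet\prime}$. If the mark belongs to an object $K^\bullet(X)$, the bounds for several objects and for large polymers give $C\|K^\bullet\|$ as before. In the sum in \eqref{linear}, each $b$ has the factor $R^2\cdot CR^{-3}$. The marked excursion visits $b^+$, and the others supply $Ch^{-7/2}(k/R)^3$ if $k\le R$, or $Ch^{-7/2}(k/R)^{5/2}$ if $k>R$. This contributes $CR^{-1/2}\|K^\bullet\|$. Next, $(Q-\caR Q)^\bullet$ has mean zero, so its factor $I'$ can be replaced by $I'-1$. Every remaining term then contains a marked factor of size $\tO(h^2)\,|(\dot v,P^\bullet,0)|\,\pi(s')/s'$, and an unmarked factor of size $\tO(\pi(s')+g(s'))$. By \eqref{pig}, $\pi(\pi+g)\lesssim g\,e^{s'/h}$. Further objects are summed with \eqref{object}. Therefore
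$$
\|K^{\bullet\prime}\|\le C\|K^\bullet\|+\tO(h^2)\,|(\dot v,P^\bullet,0)|,
$$
and \eqref{perp} follows.

At level $1$ we have $\dot v_1=a_1^2$, $\dot v_2=\dot v_3=P^\bullet=0$, and $\|K^\bullet\|\lesssim h^2\dot v_1$, by the same bound. Since $\dot v_1'=R^2\dot v_1+\tO(|\xi|_\perp)$, induction gives $\dot v_1'=R^2\dot v_1(1+o(1))$ and $|\xi|_\perp\lesssim h^{-1/4}\dot v_1$. This proves the claims for one mark.

For several marks we show by induction that the norm of $K$, divided by $\dot v_1$ for each mark, is at most $1/h$. A new polymer $U$ with $N\ge2$ marks has $|U|\ge cN\sqrt h$. The sum over families converges with the weight $(2\Gamma)^{|U|}$, at a cost $e^{CM^3}$ at most for each mark. The factor $2^{-|U|}$ absorbs this cost.
\end{proof}

\section{The tricritical behavior}\label{sectri}

We can now prove Theorem \ref{thmmain}. Fix $L$, a number $0<\varepsilon<\frac12$, and a small absolute constant $\gamma>0$. For small $t\ne0$, let $J$ be the first level with $|u_J|\ge h_J^{\gamma-3}$. From now on everything is at level $J$. Lengths are measured in units $a$, and times in units $a^2$. We have $J\sim|\log|t||/\log R$, and
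$$
\varrho=|u|/w\asymp h^\gamma,\qquad E=w\varrho^2\sim33\beta Y^2R^{2J}t^2J^{3/11}.
$$
Let $E_*=E/4$ if $t>0$, and $E_*=0$ if $t<0$. Let $z_\pm$ correspond to the values of $\eta$ given by
\begin{equation}\label{eta}
Z_\eta R^{2J}\eta=E/9+E_*\pm\varepsilon E .
\end{equation}
We shall prove that, for small $t$,
\begin{equation}\label{goal}
z_+\le z_c(\kappa_\theta+t)\le e^{t^2}z_- .
\end{equation}
Since $z_c$ is continuous, this shows first that $z_\theta=z_c(\kappa_\theta)$. As $\varepsilon$ is arbitrary, Theorem \ref{thmmain} follows, with $\caA_-$ and $\caA_+$ proportional to $\frac19$ and $\frac19+\frac14$.

Let $\lambda_*=E\varrho^2/(Z_\lambda R^{2J})$ and $0\le\lambda\le\lambda_*$. We apply Cauchy's estimate to \eqref{mass} on the disc $R^{2J}|\lambda|\le\frac12h^{-12/5}$. It gives $\dot v_1\sim Z_\lambda R^{2J}$ and
\begin{equation}\label{v1}
v_1=E_*\pm\varepsilon E+\lambda\dot v_1+o(E).
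\end{equation}
Moreover $v_2\sim u$ and $v_3\sim w$, while $[P_1],[P_2],[P_3]$ are $o(E),o(u),o(w)$.

\smallskip\noindent{\it The upper bound for the free energy.}
Let $\hat I(B)=\max(I(B),e^{-s(B)/2h})$ and $\chi(s)=\min(Es+ws^3,s/h)$. We have $I\le Ce^{-s/h}\hat I$, and $g(s)e^{-s/2h}\le C\chi(s)$. The activities without marks therefore satisfy
\begin{equation}\label{dom}
|\caK(X)|\le\varkappa(X)\,\hat I(X^+)\max_{B\subset X^+}\chi(s(B)),\qquad \sum_{X\ni B}\Gamma^{|X|/2}\varkappa(X)=o(1).
\end{equation}
Hence the weight without marks is at most $\prod_B\hat I(B)e^{o(1)\chi(s(B))}$ in absolute value. For $\rho\ge0$ and $0<\theta<1$ we have $u\rho^2+(1-\theta)w\rho^3\ge-E_*\rho/(1-\theta)$. The average of $\rho_\square^3$ over $B$ is at least $s(B)^3$. Taking $\theta$ small, we bound the product by
$$
\exp\bigl(-(v_1-E_*-\tfrac12\varepsilon E)\,T\bigr),
$$
where $T$ is the duration of the loop. By Lemma \ref{lemmarks}, a fixed number of marks multiplies this bound by a polynomial in $T$. If $z=z_+$ and $\lambda=0$, the bound is integrable, uniformly in the size of the torus. Fatou's lemma and Lemma \ref{lemcrit} (i) give $z_+\le z_c$.

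The bound is also integrable if $z=z_-$ and $\lambda=\lambda_*/2$. At $\lambda=\lambda_*$, the long loops in \eqref{defZ} therefore contribute uniformly little, and the value of $\caZ$ on the torus converges to its value on $\bbZ^3$.

\smallskip\noindent{\it The choice of the marks.}
For the other bound we take $z=z_-$ and $\lambda=\lambda_*$. Let $\nu=\lambda\dot v_1\sim E\varrho^2$ and $l=\nu^{-1/2}$. Let $p(x,\cdot)$ be the law of the walk from $x$ at an exponential time of rate $\nu$. Then
\begin{equation}\label{pieces}
\lambda^n\caZ(B_1,\dots,B_n)=\sum_{x_i\in B_i}\prod_{i=1}^np(x_i,x_{i+1})\ \bbE_x\tilde W .
\end{equation}
Here $x_{n+1}=x_1$, and $\tilde W$ is $e^{\nu T}$ times the normalized weight of Lemma \ref{lemmarks}. Under $\bbE_x$ the pieces are independent walks, killed at rate $\nu$ and conditioned on their ends. The left side of \eqref{pieces} is nonnegative, although $\tilde W$ has no sign. We may therefore keep only the sequences of blocks that suit us.

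We aim at the density $\rho_*=\varrho/2$ if $t>0$, and $\rho_*=\varepsilon\varrho/4$ if $t<0$. By \eqref{v1},
\begin{equation}\label{gain}
v_1-\nu+u\rho_*+w\rho_*^2\le-\varepsilon E/2 .
\end{equation}
Divide a cube $\Omega$ of side about $h^6$ into equal cubic {\it boxes} $\alpha$, made of blocks, of side about $l\varrho^{-8}$. Let $n_0=\nu\rho_*|\alpha|$, where $|\cdot|$ counts blocks; then $n_0\ge h$. If the distance of two boxes lies between $l\varrho^{-4}$ and $l\log^2h$, let $p_{\alpha\alpha'}$ be the minimum of $p$ on $\alpha\times\alpha'$, times the number of sites in a box. Otherwise let $p_{\alpha\alpha'}=0$. In this range $|\nabla\log p|\le C\varrho^4/l$. Hence $\sum_{\alpha'}p_{\alpha\alpha'}=1-O(\varrho^{-4})$, except near the boundary of $\Omega$.

Let $N_{\alpha\alpha'}=\lfloor n_0p_{\alpha\alpha'}\rfloor$, $d_\alpha=\sum_{\alpha'}N_{\alpha\alpha'}$, and $n=\sum_\alpha d_\alpha\sim\nu\rho_*|\Omega|$. Consider the closed sequences of $n$ boxes with exactly $N_{\alpha\alpha'}$ transitions from $\alpha$ to $\alpha'$. The matrix $N$ is symmetric and defines a connected multigraph. Such a graph has at least $\prod(d_\alpha-1)!$ Eulerian circuits \cite{AB}, so there are at least $\prod(d_\alpha-1)!/\prod N_{\alpha\alpha'}!$ sequences. Each box has at most $\varrho^C$ neighbors. By Stirling's formula, the sum of $\prod_ip_{\alpha_i\alpha_{i+1}}$ over these sequences is at least
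$$
\prod_\alpha(n_0+1)^{-\varrho^C}(d_\alpha/n_0)^{d_\alpha}\ge e^{-Cn\varrho^{-4}}.
$$

Fix such a sequence. Choose the $x_i$ uniformly in their boxes, conditioned on their blocks being at mutual distance at least $d_0=(\nu\varrho^5)^{-1/3}$. Notice that $d_0\ge\sqrt h$. The other marks exclude a fraction $O(\varrho^{-4})$ of a box. The condition thus has probability at least $e^{-Cn\varrho^{-4}}$. Given the other marks, $(x_i,x_{i+1})$ has density at most $1+o(1)$ relative to the uniform law.

Compare the pieces with the killed walks started in $\Omega$ with intensity $\nu\rho_*$. The intensity measure of the pieces is at most $1+o(1)$ times that of these walks, and it has asymptotically the same mass. After averaging over $x$, we conclude that $\bbE_x\rho_\square\le(1+o(1))\rho_*$ for every cell, and that $\bbE_xT$ and $\bbE_xs(\Omega)$ are $(1+o(1))\rho_*|\Omega|$.

Each piece contributes at most $CM$ to $\bbE_x\rho_\square$. Split the pieces into three classes without common marks, and apply Chernoff's bound through the conditional laws. With probability $1-O(e^{-\sqrt\varrho})$ we get
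\begin{equation}\label{flat}
\bbE_x\rho_\square\le(1+o(1))\,\rho_*\quad\text{for all cells.}
\end{equation}
Moving the marks inside their blocks changes the left side by $o(\varrho)$. We keep the sequences of blocks for which \eqref{flat} holds for all $x$.

\smallskip\noindent{\it The sign of the weight.}
Fix such an $x$. Call a block {\it dense} if $s(B)>10\varrho$. By the inequalities used for the upper bound, a dense block satisfies $\hat I(B)e^{\nu s+o(1)\chi(s)}\le1$. The other blocks satisfy $\hat I=I$.

Let $W_0$ be obtained from $\tilde W$ by deleting the polymers for which $X^+$ contains a dense block, and by replacing the factors of the dense blocks by $1$. Divide each remaining activity by the factors of the blocks of $X^+$. By \eqref{dom} and Lemma \ref{lemmarks}, the ratios are $O(\varkappa(X)E\varrho)$ without marks, and $O(\varkappa^\bullet(X)2^{|X|}\varrho^3)$ with marks. They are small and decay like $\Gamma^{-|X|/2}$, so the cluster expansion converges \cite{KP}. Thus $W_0>0$, and
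\begin{equation}\label{logW}
\log W_0=-\sum_{B\text{ not dense}}\bigl(V(B)-\nu s(B)\bigr)+o(1)\sum_B\chi(s(B))+O(nh^{-1/6}).
\end{equation}
The terms of the expansion that involve a block $B$ add up to $\tO(E\varrho+h^{-1/6}e^{-r})$, where $r$ is the distance from $B$ to the marks.

Let the {\it zone} of a mark consist of the blocks within distance $\log^2h$. Define
$$
H=\log W_0+h^{-1/20}\sum_{\text{zones with a dense block}}s(\text{zone}).
$$
Then $\tilde W=e^H$ if no block is dense, and $|\tilde W|\le2e^H$ always. To see the latter, fix the polymers that contain a dense block. The sum over the other polymers differs from that in $W_0$ by a factor at most $2^{|X|}$ for each of them. By \eqref{dom}, those without marks sum to at most $\prod_{B\text{ dense}}e^{o(1)\chi(s(B))}$, which is absorbed by the dense blocks. A marked dense block, or a marked polymer inside a zone, gives a factor $1+\tO(h^{-1/4})s(\text{zone})^3$, which is absorbed by the last term of $H$. The other marked polymers have $|X|\ge c\log^2h$, and their total contribution is $o(1)$.

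We show that dense blocks are unlikely under the probability measure proportional to $e^H$. Let $N_i$ be the duration of the piece $i$ plus the number of blocks that it visits. Let $N_i'$ be the same quantity restricted to the zones, and
$$
\Sigma_i=C_R(\log h)^CE\varrho\,N_i+h^{-1/30}N_i' .
$$
Replacing the piece $i$ changes $H$ by at most the sum of the old and new values of $\Sigma_i$.

For the unconditioned killed walk, $e^{c\nu N_i}$ has bounded expectation. So has $\exp(\varrho^{-C}N_i')$, by Kac's formula: from any starting point, the mean of $N_i'$ is $\tO(1+l^2/d_0^3)$. To pass to the conditioned walk, cut it at half its duration and apply the heat kernel bounds to the other half. The ends are at distance between $l\varrho^{-4}$ and $l\log^2h$, so this costs a factor $e^{\tO(1)}$. Since $E\varrho\sim\nu/\varrho$ and $\gamma$ is small,
$$
\bbE_x\exp(\varrho^{3/4}\Sigma_i)\le e^{\tO(1)}.
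$$
Given the other pieces, the law of the piece $i$ under $e^H$ therefore has density at most $(1+o(1))e^{\Sigma_i}$. This is $1+o(1)$ outside an event whose contribution is smaller than any power of $1/h$.

Let $s_i$ be the time that the piece $i$ spends in a block $B$. By Kac's formula, $\bbE_xs_i^p\le C^pp!\,\bbE_xs_i$. For a small constant $\theta$, the conditional expectation of $e^{\theta s_i}$ is then at most $1+2\theta\,\bbE_xs_i+h^{-100}$. We condition on all pieces but one, successively, and use \eqref{flat}. The probability that $B$ is dense is found to be at most $e^{-c\varrho}$. Up to a negligible probability, the loop stays within distance $h^7$ of $\Omega$. Hence no block is dense, with probability $1-o(1)$. By Jensen's inequality,
\begin{equation}\label{jensen}
\bbE_x\tilde W\ge\tfrac12\,\bbE_xe^H\ge\tfrac12\exp\bbE_x\log W_0 .
\end{equation}

\smallskip\noindent{\it The lower bound for the free energy.}
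In dense blocks $V(B)\ge\nu s(B)$, so we can extend the first sum in \eqref{logW} to all blocks. By independence and Kac's formula, $\bbE_x\rho_\square^p\le\bbE_x\rho_\square\,(\bbE_x\rho_\square+\tO(1))^{p-1}$ for $p=2,3$. With \eqref{flat}, this bounds the positive terms. If $u<0$, we also use $M^{-3}\sum_\square\bbE_x\rho_\square^2\ge(\bbE_xs(\Omega))^2/|\Omega|$. By \eqref{gain}, the average of $\bbE_x\log W_0$ over $x$ is at least
$$
\tfrac13\,\varepsilon E\rho_*|\Omega|\ge\tfrac14\,\varepsilon n\varrho^{-2}.
$$
The choice of the marks has cost only $e^{-Cn\varrho^{-4}}$. From \eqref{pieces}, \eqref{jensen}, and Jensen's inequality in $x$, we obtain
$$
\lambda^n\sum_{B_1\subset\Omega}\ \sum_{B_2,\dots,B_n}\caZ(B_1,\dots,B_n)\ge\exp\bigl(\tfrac15\varepsilon n\varrho^{-2}\bigr)\ge\exp(h^{14}).
$$
This holds on all large tori for a fixed finite set of sequences, and therefore on $\bbZ^3$.

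Suppose that $z_-\le z_ce^{-t^2}$. By Lemma \ref{lemcrit} (ii), the left side is then at most $C_L|\Omega|\,a^3t^{-10}$. This is $\exp(O(h^3))$, because $\log a$, $|\log|t||$ and $h^3$ are all of order $J$. The contradiction proves \eqref{goal}, and with it Theorem \ref{thmmain}. \qed

\end{document}
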